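\documentclass[a4paper,leqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A trace bound for weighted Rademacher matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B20, Secondary 15B52, 46B09}

\begin{abstract}
We give a short combinatorial proof of Latała's two-sided estimate for the expected
spectral norm of Rademacher matrices with $\{0,1\}$-weights. The argument works for
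arbitrary real weights, so it also removes the factor $\log\log\log n$ from his general
bound and proves the conjecture of Latała and Świątkowski.
\end{abstract}

\maketitle

\section{Introduction and main results}

A natural problem about a random matrix with independent entries of different sizes is to
determine the order of its spectral norm. For Gaussian entries the answer is known up to
universal constants \cite{BvH,LvHY}. This note concerns random signs, for which a comparison
with the Gaussian case may lose an unbounded factor.

Let $A=(a_{i,j})_{i,j\leq n}$ be a real matrix and let $X_A=(a_{i,j}\ve_{i,j})_{i,j\leq n}$,
where the $\ve_{i,j}$ are independent and uniform on $\{-1,1\}$. We write $\|\cdot\|$ for the
spectral norm, $\|S\|_p=(\Ex|S|^p)^{1/p}$ for a random variable $S$, and
$\Log x=\max\{1,\log x\}$. The symbols $\lesssim$, $\gtrsim$ and $\sim$ hide universal
constants. Put
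\[
\sigma_A:=\max\Bigl\{\max_i\|(a_{i,j})_j\|_2,\ \max_j\|(a_{i,j})_i\|_2\Bigr\},
\qquad
R_A(p):=\sup_{\|s\|_2,\|t\|_2\leq 1}\|\langle s,X_At\rangle\|_p
\]
and
\[
\Gamma_A:=\max_{1\leq k\leq n}\ \min_{I\subset[n],\,|I|\leq k}R_{A\setminus I}(\Log k),
\qquad\text{where } A\setminus I:=(a_{i,j}\ind_{\{i,j\notin I\}})_{i,j\leq n}.
\]

One always has $\|X_A\|\geq\sigma_A$. In the other direction, Seginer \cite{Se} obtained
$\Ex\|X_A\|\lesssim(\Log n)^{1/4}\sigma_A$, with an optimal power of the logarithm.
Latała and Świątkowski \cite{LS} proved that $\Ex\|X_A\|\gtrsim\sigma_A+\Gamma_A$ and
conjectured that the two sides are comparable. Latała confirmed this for weights in $\{0,1\}$
\cite[Theorem 1.1]{La}, and for general weights up to a factor $\Log\Log\Log n$
\cite[Theorem 1.9]{La}. Meller \cite{Me} adapted his method to entries with regularly growing
moments, losing a power of $\Log\Log n$. We prove the estimate for all weights, with no loss.

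\begin{thm}
\label{thm:main}
Every real $n\times n$ matrix $A$ satisfies
\begin{equation}
\label{eq:logn}
\Ex\|X_A\|\lesssim\sigma_A+R_A(\Log n)
\end{equation}
and
\begin{equation}
\label{eq:twosided}
\Ex\|X_A\|\sim\sigma_A+\Gamma_A.
\end{equation}
\end{thm}

The case $a_{i,j}\in\{0,1\}$ is exactly \cite[Theorem 1.1]{La}. Theorems 1.6, 1.8 and 1.9 of
\cite{La} follow as well, since they assert these upper bounds with an additional term or
factor.

\begin{rem}
For $E\subset[n]\times[n]$ and $p\geq1$ one has
$R_{\ind_E}(p)\sim\max\{\|\ind_F\|\colon F\subset E,\ |F|\leq p\}$ by
\cite[Proposition 1.4]{LS}. Substituting this into Theorem \ref{thm:main} gives the
graph-theoretic formulas of \cite[Corollary 1.3]{La}.
\end{rem}

Theorem \ref{thm:main} rests on the following inequality.

\begin{thm}
\label{thm:trace}
For every real $n\times n$ matrix $A$ and every integer $k\geq1$,
\[
\Ex\|X_A\|^{2k}\leq\Ex\tr\bigl((X_AX_A^T)^k\bigr)\leq n\bigl(8\sigma_A+8R_A(2k)\bigr)^{2k}.
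\]
\end{thm}

The argument in \cite{La} treats the norm as the supremum of a Bernoulli process. It combines
a multiscale decomposition of unit vectors, a greedy selection of vertices, a Gaussian
comparison and a preliminary bound with logarithmic losses. Our proof of Theorem
\ref{thm:trace} uses only counting and the multinomial theorem. The possibility of a proof by
traces was raised in \cite[Remark 1.4]{La}.

Here is the idea. The trace is a sum over closed walks, which we group according to the
multigraph of edges they use. Up to a factor $C^k$, the total contribution of the multigraphs
with one given degree sequence $(d_v)$ is bounded by a part of the multinomial expansion of
$\Ex\langle s,X_At\rangle^{2k}$, where the coordinates of $s$ and $t$ are proportional to
$\sqrt{d_v}$. There are too many degree sequences to add up these bounds, because their supports
may lie anywhere. We therefore take out a spanning tree first. Summing over the trees costs
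$C\sigma_A^2$ per edge, and once the tree is fixed at most $4^k$ degree sequences remain.

The other ingredients have precedents. Bounding norms by traces is classical; see
\cite{FK,Se,BvH}. The encoding of a walk in Lemma \ref{lem:walks} is the one behind the BEST
theorem on Euler circuits \cite{AB}, which is applied to spectral radii of inhomogeneous
matrices in \cite{Han}. Lemma \ref{lem:trees} is a weighted form of the standard count of
connected sets by ordered trees, used in \cite[Lemma 3.2]{La}. The passage to
\eqref{eq:twosided} is a version of the block decomposition of \cite{LvHY} and
\cite[Remark 4.5]{LS}, and the lower bound follows the argument of \cite{LS}. All these steps
are proved below.

The only result we quote in the proofs is the moment comparison for real linear combinations
$S$ of independent signs,
\begin{equation}
\label{eq:khin}
\|S\|_q\leq2\sqrt{q/p}\,\|S\|_p,\qquad 1\leq p\leq q.
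\end{equation}
It is a consequence of Bonami's inequality $\|S\|_q\leq\sqrt{(q-1)/(p-1)}\,\|S\|_p$ for
$1<p\leq q$ \cite{Bo} and of the Khintchine inequality $\|S\|_2\leq\sqrt2\|S\|_1$ \cite{Sz}.
With it, Theorem \ref{thm:trace} gives \eqref{eq:logn} at once, in a stronger form.

\begin{cor}
\label{cor:moments}
If $p\geq\Log n$, then $(\Ex\|X_A\|^p)^{1/p}\sim\sigma_A+R_A(p)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:trace} with $k=\lceil p\rceil$. Then $n^{1/(2k)}\leq\sqrt e$, and
$R_A(2k)\leq4R_A(p)$ by \eqref{eq:khin}. The lower bound holds because $\|X_A\|\geq\sigma_A$ and
$\|X_A\|\geq|\langle s,X_At\rangle|$ whenever $\|s\|_2,\|t\|_2\leq1$.
\end{proof}

\textbf{Organization of the paper.} Section \ref{sec:tools} contains three counting lemmas,
which are combined in Section \ref{sec:trace} to prove Theorem \ref{thm:trace}.
Estimate \eqref{eq:twosided} is deduced in Section \ref{sec:main}.

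\section{Tools}
\label{sec:tools}

From now on $X=X_A$ and $\sigma=\sigma_A$. We work in the complete bipartite graph whose vertex
set $V$ consists of the $n$ rows and the $n$ columns. The edge $f=(i,j)$ joins row $i$ to column
$j$ and carries the number $a_f=a_{i,j}$.

A \emph{multigraph} is a family $\nu=(\nu_f)$ of nonnegative integers indexed by the edges.
Its size and its degrees are $|\nu|:=\sum_f\nu_f$ and $d_v(\nu):=\sum_{f\ni v}\nu_f$. The degrees
of the rows add up to $|\nu|$, and so do those of the columns. With the convention $0^0=1$,
define
\[
w(\nu):=\prod_{v\in V}d_v(\nu)!\ \prod_f\frac{a_f^{2\nu_f}}{(2\nu_f)!}.
\]

Fix an integer $k\geq1$ and a row $o$. Let $\mathcal C_k$ be the set of multigraphs of size $k$
whose edges $\{f\colon\nu_f>0\}$ form a connected graph containing $o$. Let $\mathcal T_r$ be
the set of trees with $r$ edges that contain $o$. We regard a tree as a multigraph with values
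in $\{0,1\}$.

\begin{lem}
\label{lem:walks}
We have $\Ex\bigl((XX^T)^k\bigr)_{o,o}\leq4^k\sum_{\nu\in\mathcal C_k}w(\nu)$.
\end{lem}

\begin{proof}
The left-hand side is the sum, over closed walks of length $2k$ starting at $o$, of the expected
product of the entries of $X$ along the walk. A walk contributes zero unless it traverses each
edge $f$ an even number of times, say $2\nu_f$. In that case $\nu\in\mathcal C_k$, the walk
contributes $\prod_fa_f^{2\nu_f}$, and it leaves each vertex $v$ exactly $d_v(\nu)$ times.

Fix $\nu$, and let $m_{v,u}$ denote the number of steps from $v$ to $u$. A walk starting at $o$ is
determined once we list, for each $v$, the destinations of its successive steps out of $v$.
Hence at most $\prod_vd_v(\nu)!/\prod_{v,u}m_{v,u}!$ walks have given numbers $(m_{v,u})$.
If $f$ joins $u$ and $v$, then $m_{u,v}+m_{v,u}=2\nu_f$. So the number of walks corresponding to
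$\nu$ is at most
\[
\prod_vd_v(\nu)!\ \prod_f\sum_{m=0}^{2\nu_f}\frac1{m!\,(2\nu_f-m)!}
=4^k\prod_vd_v(\nu)!\ \prod_f\frac1{(2\nu_f)!}.
\qedhere
\]
\end{proof}

The next lemma is the point at which $R_A$ enters.

\begin{lem}
\label{lem:degrees}
Let $0\leq l\leq k$ be an integer and let $d=(d_v)_{v\in V}$ be nonnegative integers with sum
$2l$. Then
\[
\sum_{\mu\colon d(\mu)=d}w(\mu)\leq\bigl(2R_A(2k)\bigr)^{2l},
\]
where the sum runs over all multigraphs with degree sequence $d$.
\end{lem}

\begin{proof}
For $l=0$ both sides equal $1$. Suppose that $l\geq1$ and that the sum is nonempty. Then the
restrictions of $(\sqrt{d_v/l})_{v\in V}$ to the rows and to the columns are unit vectors; call
them $s$ and $t$. By the multinomial theorem,
\[
R_A(2k)^{2l}\geq\Ex\langle s,Xt\rangle^{2l}
=(2l)!\sum_{|\mu|=l}\ \prod_v\Bigl(\frac{d_v}l\Bigr)^{d_v(\mu)}
\prod_f\frac{a_f^{2\mu_f}}{(2\mu_f)!}
\geq\frac{(2l)!}{l^{2l}}\sum_{\mu\colon d(\mu)=d}w(\mu).
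\]
In the last step we kept only the terms with $d(\mu)=d$ and used $d_v^{d_v}\geq d_v!$.
It remains to note that $(2l)!\geq(2l/e)^{2l}\geq(l/2)^{2l}$.
\end{proof}

\begin{lem}
\label{lem:trees}
For every $r\geq1$ we have $\sum_{T\in\mathcal T_r}w(T)\leq(2\sigma)^{2r}$.
\end{lem}

\begin{proof}
Root $T$ at $o$ and let $c_v$ be the number of children of $v$. Since
$d_v(T)!\leq(c_v+1)!\leq2^{c_v}c_v!$ and $\sum_vc_v=r$,
\[
w(T)=2^{-r}\prod_vd_v(T)!\prod_{f\in T}a_f^2\leq\prod_vc_v!\prod_{f\in T}a_f^2.
\]
The factor $\prod_vc_v!$ counts the ways to order the children of every vertex. It therefore
suffices to bound the sum of $\prod_{f\in T}a_f^2$ over trees equipped with such an ordering.

An ordered tree is determined by its unlabelled shape and by a labelling of the vertices of the
shape with elements of $V$. The root gets the label $o$, and rows alternate with columns. The
number of shapes is the $r$-th Catalan number, which is at most $4^r$. Fix a shape, allow labels
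to repeat, and sum over the labels by removing one non-root leaf at a time. Each of the $r$
summations gives the squared length of a row or a column of $A$, which is at most $\sigma^2$.
The total is thus at most $4^r\sigma^{2r}$.
\end{proof}

\section{Proof of Theorem \ref{thm:trace}}
\label{sec:trace}

Choosing a spanning tree, we write each $\nu\in\mathcal C_k$ as $\nu=T+\mu$. Here
$T\in\mathcal T_r$ for some $1\leq r\leq k$, and $\mu$ is a multigraph of size $k-r$ whose degrees
vanish outside the $r+1$ vertices of $T$. Use $(x+y)!\leq2^{x+y}x!\,y!$ at the vertices and
$(x+y)!\geq x!\,y!$ at the edges. As $\sum_vd_v(\nu)=2k$, this gives
\begin{equation}
\label{eq:split}
w(\nu)\leq4^kw(T)w(\mu).
\end{equation}

For a fixed $T$, the degree sequence of $\mu$ consists of $r+1$ nonnegative integers with sum
$2k-2r$. The number of such sequences is
\[
\binom{2k-r}{2k-2r}\leq\binom{2k}{2k-2r}=\binom{2k}{2r}.
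\]
Applying in turn Lemma \ref{lem:walks}, inequality \eqref{eq:split}, Lemma \ref{lem:degrees} and
Lemma \ref{lem:trees}, we obtain
\begin{align*}
\Ex\bigl((XX^T)^k\bigr)_{o,o}
&\leq16^k\sum_{r=1}^k\ \sum_{T\in\mathcal T_r}w(T)\binom{2k}{2r}\bigl(2R_A(2k)\bigr)^{2k-2r}
\\
&\leq16^k\sum_{r=1}^k\binom{2k}{2r}(2\sigma)^{2r}\bigl(2R_A(2k)\bigr)^{2k-2r}
\leq\bigl(8\sigma+8R_A(2k)\bigr)^{2k}.
\end{align*}
Summing over the $n$ rows $o$ bounds the expected trace. Finally, $\|X\|^{2k}$ is the largest
eigenvalue of the positive semidefinite matrix $(XX^T)^k$, so it is at most the trace.
\qed

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main}

Estimate \eqref{eq:logn} is contained in Corollary \ref{cor:moments}, so only
\eqref{eq:twosided} is left. By homogeneity we may assume that $\sigma=1$.

\subsection{The upper bound}

Let $N_l:=2^{5^l}$ for $l\geq1$. Choose sets $I_l\subset[n]$ with $|I_l|\leq N_l$ and
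$R_{A\setminus I_l}(\Log N_l)\leq\Gamma_A$, taking $I_l=[n]$ when $N_l\geq n$. Define
$U_0:=\emptyset$, $U_1:=I_1$ and, for $l\geq1$,
\[
U_{l+1}:=U_l\cup I_{l+1}\cup
\bigl\{j\colon\ \max\{a_{i,j}^2,a_{j,i}^2\}>N_l^{-3}\text{ for some }i\in U_l\bigr\}.
\]
A row or a column has at most $N_l^3$ entries whose square exceeds $N_l^{-3}$. Since
$2N_l+N_l^5+4N_l^4\leq2N_l^5=2N_{l+1}$, induction gives $|U_l|\leq2N_l$.

Let $\lambda(i)$ be the first $l$ with $i\in U_l$, and split
\[
X=D_{-1}+D_0+D_1+Y+Z.
\]
Here $D_h$ keeps the entries with $\lambda(j)-\lambda(i)=h$, while $Y$ and $Z$ keep those with
$\lambda(j)-\lambda(i)\geq2$ and $\lambda(j)-\lambda(i)\leq-2$, respectively.

By construction $Y_{i,j}^2\leq N_{\lambda(i)}^{-3}$. So if $i\neq i'$ and
$\max\{\lambda(i),\lambda(i')\}=l$, then
\[
\Ex\bigl((YY^T)_{i,i'}\bigr)^2=\sum_jY_{i,j}^2Y_{i',j}^2\leq N_l^{-3}.
\]
There are at most $4N_l^2$ such pairs $(i,i')$. Hence the off-diagonal part of $YY^T$ has
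expected squared Hilbert--Schmidt norm at most $\sum_l4/N_l\leq1$. The diagonal entries of
$YY^T$ lie in $[0,1]$, so $\Ex\|Y\|^2\leq2$. The same argument applied to $Z^T$ gives
$\Ex\|Z\|^2\leq2$.

Now fix $h\in\{-1,0,1\}$. Let $B_l$ be the matrix that keeps the entries of $A$ with
$\lambda(j)-\lambda(i)=h$ and $\min\{\lambda(i),\lambda(j)\}=l$. Different blocks $B_l$ occupy
disjoint sets of rows and disjoint sets of columns, so $\|D_h\|=\max_l\|X_{B_l}\|$.

Put $p_l:=2\cdot5^{l+1}$. By Jensen's inequality, replacing entries of $A$ by zeros does not
increase $R_A(p)$. For $l\geq2$ the block $B_l$ avoids the rows and columns in $I_{l-1}$, and
$p_l\sim\Log N_{l-1}$. Thus \eqref{eq:khin} yields
\[
R_{B_l}(p_l)\lesssim R_{A\setminus I_{l-1}}(\Log N_{l-1})\leq\Gamma_A\quad(l\geq2),
\qquad
R_{B_1}(p_1)\lesssim R_A(2)\leq1.
\]
Moreover, $B_l$ is supported on $U_{l+1}\times U_{l+1}$ and $|U_{l+1}|\leq2^{p_l}$. Theorem
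\ref{thm:trace} with $2k=p_l$ therefore gives $\Ex\|X_{B_l}\|^{p_l}\leq K^{p_l}$ for all $l$, where
$K=C(1+\Gamma_A)$ and $C$ is universal. Consequently
\[
\frac{\Ex\|D_h\|}{2K}
\leq1+\sum_{l\geq1}\Ex\Bigl(\frac{\|X_{B_l}\|}{2K}\Bigr)^{p_l}
\leq1+\sum_{l\geq1}2^{-p_l}\leq2.
\]
Adding the five parts, we get $\Ex\|X\|\lesssim1+\Gamma_A$.

\subsection{The lower bound}

This is \cite[Theorem 1.1]{LS}; we include the argument for completeness. Let $M:=\Ex\|X\|$, so
that $M\geq\sigma=1$. Fix $1\leq k\leq n$ and put $p:=\Log k$ and
$\gamma:=\min_{|I|\leq k}R_{A\setminus I}(p)$. We have to show that $\gamma\lesssim M$.

Let $\|s\|_2,\|t\|_2\leq1$. Deleting the coordinates of $s$ and $t$ of modulus at most $p^{-1/2}$
changes $\langle s,Xt\rangle$ by a Rademacher sum of variance at most $2/p$. By \eqref{eq:khin},
this sum has $L_p$-norm at most $2$. Hence, whenever $|I|\leq k$, there are $s,t$ in the unit
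ball, supported on a common set of at most $2p$ indices outside $I$, such that
$\|\langle s,Xt\rangle\|_p\geq\gamma-2$.

Apply this $N:=\lceil k/(2p)\rceil$ times, each time taking for $I$ the union of the previous
supports. We obtain independent Rademacher sums $S_1,\ldots,S_N$ with $|S_u|\leq\|X\|$ and
$\|S_u\|_p\geq\gamma-2$. Since
\[
\prod_{u\leq N}\Pr(|S_u|\leq2M)\geq\Pr(\|X\|\leq2M)\geq\frac12>\Bigl(1-\frac1N\Bigr)^N,
\]
one of them, say $S$, satisfies $\Pr(|S|>2M)\leq1/N$.

Let $q:=\max\{1,\frac14\log N\}$, so that $q\sim p$. If $q=1$, then $\|S\|_q\leq M$. Otherwise the
Cauchy--Schwarz inequality and \eqref{eq:khin} give
\[
\|S\|_q\leq2M+N^{-1/(2q)}\|S\|_{2q}\leq2M+3e^{-2}\|S\|_q,
\]
whence $\|S\|_q\leq4M$. In both cases $\gamma\leq2+\|S\|_p\lesssim1+\|S\|_q\lesssim M$.
\qed

\end{document}
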